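\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1.}\ }
\newcommand{\epf}{\hfill$\clubsuit$\medskip}

\begin{document}
\title{Negative Schouten tensor and prescribed $\sigma_k$ curvature on all manifolds of dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $M^n$ be a smooth connected manifold of dimension $n\ge3$. If $M$ is closed, Aubin \cite{Au} showed that it carries a metric of constant negative scalar curvature. Negative Ricci curvature is also unobstructed. This was proved by Gao and Yau \cite{GY} for $n=3$ (see also Brooks \cite{Br}) and by Lohkamp \cite{L1,L2} for all $n\ge 3$. Gursky and Viaclovsky \cite{GV} deduced that every closed manifold has a metric with $Ric<0$ and constant $\det(-Ric)$. In this paper we settle the corresponding question for the Schouten tensor.

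For $t\le1$ let
\[
A^t_g=\frac1{n-2}\Big(Ric_g-\frac{tR_g}{2(n-1)}\,g\Big),
\]
so that $A_g=A^1_g$ is the Schouten tensor, and let $\lambda_g(A_g^t)$ be its eigenvalues with respect to $g$. Let $\sigma_k$ be the $k$-th elementary symmetric function and $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}\subset\R^n$. If $M$ has a boundary, $h_g$ denotes the average of its principal curvatures with respect to the outer unit normal $\nu$. For compact $M$ and given functions $\phi>0$, $\psi\le0$, consider the problem
\begin{equation}\label{main}
\begin{cases}
\sigma_k^{1/k}(-\lambda_g(A_g^t))=\phi,\quad -\lambda_g(A_g^t)\in\Gamma_k&\text{on }M,\\
h_g=\psi&\text{on }\partial M.
\end{cases}
\end{equation}
For $t=1$ this is the negative case of the $\sigma_k$ curvature equation of Viaclovsky \cite{V}.

Suppose $t<1$, and suppose that some background metric is admissible, that is, $-\lambda_g(A^t_g)\in\Gamma_k$. Then (\ref{main}) has a unique solution in its conformal class. This is due to Gursky and Viaclovsky \cite{GV} when $M$ is closed. It is due to A.~Li and H.~Zhu \cite{LZ} when $M$ has a boundary with $h_g\le0$; they also allow more general symmetric functions. To obtain a statement about all manifolds, both papers take the background metric from Lohkamp's theorem. However, $Ric_g<0$ implies $A_g^t<0$ only for $t\le0$. For $t>0$ the inequality $A^t_g<0$ is a pinching condition. For $t=1$ it says that $R_g<0$ and that each eigenvalue of $-Ric_g$ is more than $\frac{n}{2(n-1)}$ times their average.

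The case $t=1$, $k\geq2$ thus presents two difficulties. The first is to find an admissible metric. If $\partial M\neq\emptyset$ and no boundary condition is imposed, every conformal class contains one when $k\le n/2$ or $n=3$, by the work of Yuan \cite{Y} and of Duncan and Nguyen \cite{DN1,DN2}. Fang and Gursky \cite{FG} found topological obstructions, in certain conformal classes, to admissible metrics that blow up at the boundary. For closed manifolds we know of no earlier existence result, for any $k\ge2$, that is valid for arbitrary topology. The second difficulty is regularity. The Hessian estimates of \cite{GV,LZ} break down at $t=1$, and solutions in a fixed conformal class can fail to be $C^1$, as Li and Nguyen \cite{LN} and Li, Nguyen and Xiong \cite{LNX} showed for Euclidean domains.

We overcome both difficulties in all dimensions $n\ge 5$.

\begin{theorem}\label{T1}
Let $n\ge5$. Every compact $n$-manifold admits a smooth Riemannian metric whose Schouten tensor is negative definite and whose boundary, if nonempty, is totally geodesic. Every noncompact manifold without boundary of dimension at least $4$ admits a complete metric whose Schouten tensor is negative definite.
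\end{theorem}

\begin{theorem}\label{T2}
Let $M^n$ be a compact manifold, with or without boundary, let $n\ge5$ and $2\le k\le n$. For any $0<\phi\in C^\infty(M)$ and $0\ge\psi\in C^\infty(\partial M)$ there is a smooth metric solving (\ref{main}) with $t=1$. In particular, every closed manifold of dimension at least $5$ admits a smooth metric with $A_g<0$ and $\det(-g^{-1}A_g)=1$.
\end{theorem}

For closed manifolds the bound $n\ge5$ is sharp for every $k\ge2$, by two well-known observations. Suppose $-\lambda_g(A_g)\in\Gamma_2$. If $n=3$, the sectional curvature is negative. If $n=4$, then $8\pi^2\chi(M)=\int(\frac14|Weyl|^2+4\sigma_2(\lambda_g(A_g)))>0$. So $S^1\times S^2$ and $S^1\times S^3$ have no admissible metric.

Since $A^t_g=A_g+\frac{1-t}{n-2}(\tr_gA_g)g$, the metrics of Theorem \ref{T1} satisfy $A_g^t<0$ for all $t\le1$. Hence for $n\geq5$ the hypotheses of \cite{GV,LZ} can be met on every compact manifold, for every cone and every $t<1$. Theorem 1.3 of \cite{LZ} is stated for all $t<1$, but its proof passes from $Ric<0$ to $A^t<0$. Theorem \ref{T1} supplies the missing background metric for $0<t<1$ when $n\geq 5$.

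Theorem \ref{T2} follows from Theorem \ref{T1} and the next result, in which the conformal class is allowed to move slightly.

\begin{theorem}\label{T3}
Let $(M^n,g_0)$ be a compact Riemannian manifold, let $n\ge4$ and $2\le k\le n$. Assume that $-\lambda_{g_0}(A_{g_0})\in\Gamma_k$ on $M$ and $\psi:=h_{g_0}\le0$ on $\partial M$. If $\phi$ is smooth and $0<\phi<\sigma_k^{1/k}(-\lambda_{g_0}(A_{g_0}))$, then (\ref{main}) with $t=1$ has smooth solutions arbitrarily $C^1$-close to $g_0$.
\end{theorem}

We comment on the proofs. Like Gao and Yau, we start from an Einstein piece with cusps. Ours is the product of a thrice-punctured sphere with a closed manifold, and it embeds in $\R^n$. On its complement in $M$ we build a metric handle by handle, keeping the boundary mean convex, in the spirit of Lawson and Michelsohn \cite{LM}. This works for $n\ge4$, but the resulting boundary is far too large, relative to its radius of curvature, to be glued to a cusp. The main new point is that it can be made small again by metrics of Kasner type, in which one direction after another expands quickly. This step requires $4-\frac2{n-1}<n-1$, which is where $n\ge5$ enters. Theorem \ref{T3} combines Gromov's convex integration \cite{Gr} with a conformal correction. For approximate prescription of a smaller scalar curvature, see Lohkamp \cite{L3} and, by convex integration, Aliouane, Rifford and Theilli\`ere \cite{ART}.

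The paper is arranged as follows. Section 2 contains the basic formulas and two lemmas on collars. Handles are attached in Section 3, and the boundary is shrunk in Section 4. Section 5 develops the perturbations needed for the equation. Theorem \ref{T1} is proved in Section 6, and Theorems \ref{T2} and \ref{T3} in Section 7.

\section{Collars}

Throughout, $m=n-1\ge3$. We call $g$ {\it Schouten negative} if $A_g<0$, that is, if
\[
B_g:=-(n-2)A_g=-Ric_g+\frac{R_g}{2m}\,g
\]
is positive definite. Under a conformal change,
\begin{equation}\label{conf}
-A_{e^{2u}g}=W_g^u-A_g,\qquad h_{e^{2u}g}=e^{-u}(h_g+u_\nu),
\end{equation}
where $W_g^u=\nabla_g^2u-du\otimes du+\frac12|\nabla u|_g^2\,g$.

Let $N^m$ be closed and let $g=dr^2+\gamma_r$ on $[r_0,r_1]\times N$. Put $S=\frac12\gamma^{-1}\gamma'$ and $H=\tr S$, where $'=\partial_r$. Then $Ric_g(\partial_r,\partial_r)=-H'-|S|^2$ and $Ric_g|_{TN}=Ric_\gamma-S'-HS$. Together with the Codazzi equation this gives
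\begin{equation}\label{B}
\begin{aligned}
B_g(\partial_r,\partial_r)&=\frac{m-1}{m}H'+\frac{(2m-1)|S|^2-H^2+R_\gamma}{2m},\\
B_g(\partial_r,\cdot)|_{TN}&=dH-\operatorname{div}_\gamma S,\\
B_g|_{TN}&=(S'+HS-Ric_\gamma)^\circ+\frac{\Theta(\gamma,S)}{2m}\,I.
\end{aligned}
\end{equation}
Here ${}^\circ$ denotes the trace-free part and
\[
\Theta(\gamma,S)=H^2-|S|^2-R_\gamma .
\]
In particular $\Theta>0$ on every hypersurface of a Schouten negative manifold.

We call the pair $(\gamma,S)$ the {\it datum} of a slice. A boundary is {\it mean convex} if $H>0$ for the outer normal. A {\it collar} is a Schouten negative metric $dr^2+\gamma_r$. Multiplying a metric by $c^2$ replaces $(\gamma,S)$ by $(c^2\gamma,c^{-1}S)$. We write $(\gamma_0,S_0)\leadsto(\gamma_1,S_1)$ if some collar has these initial and final data, each up to such a rescaling.

The first lemma is the usual smoothing by mollification; compare \cite{Mia}. It shows that $\leadsto$ is transitive.

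\begin{lemma}\label{glue}
Suppose two Schouten negative metrics on the two sides of a closed hypersurface $N$ induce the same datum on $N$, for a common choice of normal direction. Then they can be joined to a smooth Schouten negative metric by a change in an arbitrarily small neighborhood of $N$.
\end{lemma}

\pf{Lemma \ref{glue}} In Fermi coordinates the joined metric is $g=dr^2+\gamma_r$, where $r\mapsto\gamma_r$ is $C^1$ and piecewise smooth, with values in the smooth metrics on $N$. By (\ref{B}), $B_g$ is affine in $\gamma''$, with coefficients that depend only on $\gamma$, $\gamma'$ and their derivatives along $N$. These coefficients are continuous across $r=0$. So if we mollify $\gamma_r$ in $r$ at scale $\ep$, the new tensor $B$ differs from the mollification of $B_g$ by $o(1)$, uniformly. It is therefore positive definite for small $\ep$. Away from $r=0$ the mollified metrics converge smoothly, and we patch them to $g$ with a fixed cut-off function of $r$. \epf

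\begin{lemma}\label{end}
Let $(\gamma,S)$ be a datum on $N$ with $H\ge0$ and $\Theta(\gamma,S)>0$, and let $\hat\gamma$ be any metric on $N$. Then there are $c>0$ and a Schouten negative metric $dr^2+\gamma_r$ on $[0,\infty)\times N$, with initial datum $(\gamma,S)$, such that $\gamma_r=e^{2cr}\hat\gamma$ for large $r$. In particular,
\[
(\gamma,S)\leadsto(\Lambda^2\hat\gamma,I)\quad\text{for all sufficiently large }\Lambda .
\]
\end{lemma}

\pf{Lemma \ref{end}} Fix a path of metrics $\kappa_r$ with initial datum $(\gamma,S)$ and $\kappa_r=\hat\gamma$ for $r\ge1$. By (\ref{B}), the metric $g_c=dr^2+e^{2cr}\kappa_r$ satisfies $B_{g_c}=\frac{m-1}2c^2g_c+O(c)$, uniformly on $[0,\infty)\times N$. Fix $c$ so large that $g_c$ is Schouten negative. Its initial datum is $(\gamma,S+cI)$.

We reach this datum, up to a small error, in a thin layer. For $0\le s\le1$ define symmetric tensors $Q(s)$ on $N$ by $Q(0)=\dot Q(0)=0$ and
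\[
\tfrac12\gamma^{-1}\ddot Q(s)=2S^2+Ric_\gamma-(H+mcs)S .
\]
For $r=\ep s\in[0,\ep]$ put
\[
\gamma_r=e^{cr^2/\ep}\big(\gamma+2r\gamma S+\ep^2Q(r/\ep)\big).
\]
With errors measured in any $C^l(N)$, we have $\gamma_r=\gamma+O(\ep)$ and
\[
S_r=S+csI+O(\ep),\qquad S_r'=\frac c\ep I+Ric_\gamma-(H+mcs)S+O(\ep).
\]
Hence $(S_r'+H_rS_r-Ric_{\gamma_r})^\circ=O(\ep)$, and the tangential block of $B$ is
\[
\frac1{2m}\Big(\Theta(\gamma,S)+2(m-1)csH+m(m-1)c^2s^2\Big)I+O(\ep).
\]
It is uniformly positive definite. The mixed block is bounded, and $B(\partial_r,\partial_r)=(m-1)c/\ep+O(1)$. So the layer is Schouten negative for small $\ep$.

The datum of the layer at $r=\ep$ differs from that of $g_c$ at $r=\ep$ by $O(\ep)$. A change of $g_c$ on $[\ep,1]\times N$ which is $O(\ep)$ in $C^2$ makes the two data equal and keeps $g_c$ Schouten negative. Now apply Lemma \ref{glue}. \epf

\section{Handle Attachments}

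We use the following theorem of Lohkamp (\cite[Theorem 4]{L1}, proved in \cite{L2}). {\it On a manifold of dimension at least $3$, let a metric with $Ric<0$ be given near a closed, possibly empty, subset. Then the manifold has a metric with $Ric<0$ which agrees with the given one on that subset.} We apply it only in dimension $m$.

\begin{lemma}\label{handle}
Let $X^n$, $n\ge4$, be a compact Schouten negative manifold, not necessarily connected, and let $N$ be a mean convex union of components of $\partial X$. Let $X'$ be obtained by attaching to $N$ a handle of index $j$, $1\le j\le n-1$. Then $X'$ has a Schouten negative metric for which the boundary replacing $N$ is mean convex. This metric agrees with the given one on $X$ outside an arbitrarily small neighborhood of $N$.
\end{lemma}

\pf{Lemma \ref{handle}} Put $l=n-j\ge1$, and let $S^{j-1}\times\R^l\subset N$ be the attaching region. We write $y$ for the variable in $\R^l$.

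{\bf Step 1.} {\it Choice of constants.} Fix a smooth nonincreasing function $\chi(z)$ with $\chi=1$ for $z\le2$ and $\chi=0$ for $z\ge3$. For $0<c<1$ and $0<\ep<\frac12$ let
\[
u=c\,\chi(z)\sqrt{|y|^2+\ep^2}.
\]
Consider a metric $g=z^{-2}(dz^2+|dy|^2+\gamma_S)$, where $\gamma_S$ is any metric on $S^{j-1}$. The function $\sqrt{|y|^2+\ep^2}$ is convex and its gradient has length at most $1$. Hence $W_g^u\ge-Ccg$ on $\{1\le z\le3,\ |y|\le1\}$, where $C$ depends only on $n$ and $\chi$. Fix $c$ so that
\begin{equation}\label{small}
W_g^u\ge-\tfrac18g\quad\text{on }\{1\le z\le3,\ |y|\le1\}.
\end{equation}

Next fix a smooth nondecreasing $\rho_0(z)$ with $\rho_0=0$ for $z\le1$ and $\rho_0=z$ for $z\ge2$. Let $\rho=\eta\rho_0$, where $0<\eta<\frac18$ is so small that $|\rho''|<c$. In the $(\varrho,z)$-plane let $\mathcal C$ be a smooth curve which is given by $\varrho=\rho(z)$ for $1\le z\le4$ and continues as a graph $z=f(\varrho)$, $\varrho\ge4\eta$, with
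\begin{equation}\label{f}
f'\ge0,\qquad \frac{ff''}{1+f'^2}>-2,\qquad f\equiv z_1\ \text{ for }\varrho\ge\varrho_1,
\end{equation}
for some constants $z_1,\varrho_1$. To obtain $f$, follow the line $z=\varrho/\eta$ up to $z=5$. Then follow the tangent circle centered on $\{z=0\}$ up to its highest point, and then the horizontal line. On these pieces $ff''/(1+f'^2)$ equals $0,-1,0$, so it suffices to mollify at the two junctions. Let $\mathcal R$ be the closed part of the strip $\{1\le z\le z_1\}$ lying to the left of $\mathcal C$, with $\varrho\le\varrho_1$.

{\bf Step 2.} {\it The end.} Choose a metric $\hat\gamma$ on $N$ which is the product of a round metric and $|dy|^2$ on $S^{j-1}\times\{|y|\le1\}$. Attach to $N$ the end given by Lemma \ref{end}, using Lemma \ref{glue}. We multiply the metric by a constant, which can be undone afterwards. Then for every large $\Lambda$ the far part of the end can be written as
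\[
g=z^{-2}(dz^2+\Lambda^2\hat\gamma),\qquad 0<z\le z_1+1.
\]
Here $A_g=-\frac12g+O(\Lambda^{-2})$. Rename $\Lambda y$ as $y$. Fix $\Lambda$ so large that $A_g\le-\frac14g$ and that $g$ has the form of Step 1 on $\{|y|\le\varrho_1+1\}$, where $\gamma_S$ is a round metric of radius $\Lambda$. If $j=m$, we also require that $z^{-2}(dz^2+\gamma_S)$ have negative Ricci curvature for $z\le2$.

{\bf Step 3.} {\it The core.} Let $D$ be a closed $j$-disc. Identify a neighborhood of its boundary with $S^{j-1}\times\{\frac12\le z\le1\}$, so that $\partial D=\{z=1\}$. Extend $z^{-2}(dz^2+\gamma_S)$ from this neighborhood to a metric $g_D$ on $D$, and $1/z$ to a positive function $\Phi$ on $D$. If $j=m$, use Lohkamp's theorem to arrange $R_{g_D}<0$. Near $D\times\{0\}$ in $D\times\R^l$ put
\[
\hat g=g_D+\Phi^2|dy|^2+\Phi^2|y|^2\tau,
\]
where $\tau$ is a symmetric $2$-tensor on $D$ that vanishes for $z\ge\frac34$. Thus $\hat g=g$ for $z\ge\frac34$, and $D\times\{0\}$ is totally geodesic.

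The last term of $\hat g$ vanishes to first order along $D\times\{0\}$. There it changes the Ricci tensor by $-l\tau-(\tr\tau)\Phi^2|dy|^2$, and the scalar curvature by $-2l\tr\tau$. Therefore, along $D\times\{0\}$,
\[
B_{\hat g}|_{TD}=B^0+l\Big(\tau-\frac{\tr\tau}m\,g_D\Big),
\]
where $B^0$ is the value for $\tau=0$. Note that $B^0>0$ for $z\ge\frac12$.

Let $0\le\zeta\le1$ be a smooth function on $D$ which vanishes for $z\ge\frac34$ and equals $1$ outside $\{z\ge\frac12\}$. If $j<m$, take $\tau=C\zeta g_D$ with $C$ large. If $j=m$, then $l=1$ and $\tr B^0=-\frac12R_{g_D}>0$ by (\ref{B}), and we take $\tau=-\zeta(B^0)^\circ$. In both cases
\begin{equation}\label{core}
B_{\hat g}|_{TD}>0\quad\text{along }D\times\{0\}.
\end{equation}

{\bf Step 4.} {\it The new manifold.} Let $X_\ep$ be the union of three pieces:
\begin{itemize}
\item[(a)] $X$, together with its end cut off at $z=z_1$;
\item[(b)] the set $S^{j-1}\times\{(y,z):(|y|-\ep,z)\in\mathcal R\}$;
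\item[(c)] the tube $D\times\{|y|\le\ep\}$, attached to (b) along $z=1$.
\end{itemize}
It has smooth boundary and is diffeomorphic to $X'$. Let $u$ be zero on (a), as in Step 1 on (b), and equal to $c\sqrt{|y|^2+\ep^2}$ on (c). We give $X_\ep$ the smooth metric $\tilde g$ which equals $e^{2u}g$ on (a) and (b), and $e^{2u}\hat g$ on (c). Everything except $\ep$ is now fixed.

On (a) and (b), $\tilde g$ is Schouten negative by (\ref{conf}), (\ref{small}) and Step 2. On (c) we split $W^u_{\hat g}-A_{\hat g}$ into blocks according to $TD\oplus\R^l$. Since $|y|\le\ep$, the Euclidean Hessian of $u$ in $y$ is at least $c/(2\sqrt2\,\ep)$. So the $\R^l$ block tends to $+\infty$ as $\ep\to0$. The mixed block is bounded. On $TD$ we have $du=0$, and $\nabla^2_{\hat g}u=O(\ep)$ because $D\times\{0\}$ is totally geodesic. By (\ref{core}) the $TD$ block is uniformly positive definite. Hence $\tilde g$ is Schouten negative for small $\ep$.

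{\bf Step 5.} {\it The mean curvature.} We use (\ref{conf}). On the boundary of the tube,
\[
e^uH_{\tilde g}=\frac{l-1}{\Phi\ep}+O(\ep)+\frac{mc}{\sqrt2\,\Phi}>0
\]
for small $\ep$. On the part $|y|=\rho(z)+\ep$, $1\le z\le4$,
\[
\frac{e^u}{z}\sqrt{1+\rho'^2}\,H_{\tilde g}=\frac{l-1}{|y|}-\frac{\rho''}{1+\rho'^2}+m\,\partial_{|y|}u+m\rho'\Big(\frac1z-\partial_zu\Big).
\]
Here $\partial_zu\le0$, and $\partial_{|y|}u\ge c\chi/\sqrt2$ because $|y|\ge\ep$. For $z\le2$ the right side is positive since $|\rho''|<c$. For $z\ge2$ it is positive since $\rho''=0$ and $\rho'>0$. On the part $z=f(|y|-\ep)$ we have $u=0$, and (\ref{f}) gives
\[
\sqrt{1+f'^2}\,H_{\tilde g}=\frac{ff''}{1+f'^2}+\frac{(l-1)ff'}{|y|}+m>0 .
\]
The rest of the new boundary lies in $\{z=z_1\}$, where $H_{\tilde g}=m$. \epf

\begin{prop}\label{convex}
Let $X^n$, $n\ge4$, be compact and connected, with $\partial X=\partial_0\sqcup\partial_1$, where $\partial_0$ and $\partial_1$ are unions of components and $\partial_1\ne\emptyset$. Then $X$ has a Schouten negative metric for which $\partial_0$ is totally geodesic and $\partial_1$ is mean convex.
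\end{prop}

\pf{Proposition \ref{convex}} If $\partial_0\neq\emptyset$, choose a metric $\gamma$ on it with $R_\gamma<0$. Then $\Theta(\gamma,0)>0$, and Lemma \ref{end} gives a collar which starts with $(\gamma,0)$ and ends with a mean convex slice. Since $\partial_1\ne\emptyset$, the manifold $X$ is obtained from $\partial_0\times[0,1]$ by attaching handles of index at most $n-1$ (see \cite[\S8]{Mil}). We use hyperbolic balls for the handles of index $0$, and Lemma \ref{handle} for the others. \epf

\section{Shrinking the Boundary}

In a datum $(\gamma,I)$, the metric $\gamma$ measures the size of the slice in units of its radius of curvature. Lemma \ref{end} makes this size large. In this section we decrease it.

\begin{lemma}\label{ode}
Let $(E^{m-1},g_E)$ satisfy $Ric_{g_E}=-\kappa_0g_E$ with $\kappa_0\ge0$, and let
\[
g=dr^2+a(r)^2d\theta^2+b(r)^2g_E,\qquad x=\frac{a'}a,\quad y=\frac{b'}b,\quad\kappa=\frac{\kappa_0}{b^2}.
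\]
Suppose that, for some $0<\delta<1$,
\begin{equation}\label{sys}
y'=-\frac{1-\delta}2\,(my^2+\kappa),\qquad a''=ya'+\frac m2\big((m-2)y^2+\kappa\big)a .
\end{equation}
Then $g$ is Schouten negative wherever $x\ge0$, $y\ge0$ and $y^2+\kappa>0$.
\end{lemma}

\pf{Lemma \ref{ode}} Put $V=xy+\frac{m-2}2y^2+\frac\kappa2$ and $w=\frac\delta2(my^2+\kappa)>0$. By (\ref{sys}), the eigenvalues of $-Ric_g$ in the directions $\partial_r$, $\partial_\theta$ and $TE$ are
\begin{align*}
a''/a+(m-1)(y'+y^2)&=V+(m-1)w,\\
a''/a+(m-1)xy&=mV,\\
y'+xy+(m-1)y^2+\kappa&=V+w .
\end{align*}
The last one has multiplicity $m-1$. Hence $-R_g/(2m)=V+\frac{m-1}mw$, and the eigenvalues of $B_g$ are
\[
\frac{(m-1)^2}m\,w,\qquad(m-1)\Big(V-\frac wm\Big),\qquad\frac wm .
\]
They are positive, because $w/m<\frac12(y^2+\kappa)\le V$. \epf

For the rest of this section $n\ge5$, so that $m\ge4$. Let $p=\frac2{(1-\delta)m}$, and let $q$ be the positive root of
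\begin{equation}\label{ind}
q^2-(1+p)q-\tfrac12m(m-2)p^2=0 .
\end{equation}
The other root is negative. At $\delta=0$ we have $p=2/m$ and $q=2$, so $q+(m-1)p=4-\frac2m<m$. We fix $\delta>0$ so small that
\begin{equation}\label{key}
p<1,\qquad q+(m-1)p<m .
\end{equation}

On the torus $\R^m/\Z^m$ write $[\ell_1,\dots,\ell_m]$ for the datum $(\sum\ell_i^2d\theta_i^2,I)$.

\begin{lemma}\label{flat}
There is $\mu\in(0,1)$ such that $[1,\dots,1]\leadsto[\mu,\dots,\mu]$, by a collar of the form $dr^2+\sum a_i(r)^2d\theta_i^2$.
\end{lemma}

\pf{Lemma \ref{flat}} Apply Lemma \ref{ode} on $1\le r\le T$, with $E$ a flat torus and $\theta=\theta_1$. The function $b=r^p$ solves the first equation of (\ref{sys}). The second is then an Euler equation, with indicial equation (\ref{ind}). Take the solution with $a(1)=1$ and $a'(1)=p$, so that $S=pI$ at $r=1$. The coefficients of the equation are positive, so $a$ and $a'$ stay positive. It follows that $a/r^q$ has a positive limit and that $rx\to q$ as $r\to\infty$.

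Rescale the collar so that $H=m$ on its final slice. This multiplies lengths by a factor comparable to $1/T$. The final shape operator is then $I+Z$, where $Z$ is diagonal and trace free. Since $rx\to q$ and $ry=p$, we have $I+Z\ge\ep_0I$ for some $\ep_0\in(0,1)$ independent of $T$.

We continue with a collar of length $L$ on which
\[
S=I+\chi(r)Z,\qquad \chi(r)=\frac{e^{-mr}-e^{-mL}}{1-e^{-mL}},\qquad 0\le r\le L .
\]
Here $H=m$ and $|S|^2\ge m$, so $B(\partial_r,\partial_r)>0$ by (\ref{B}). The mixed block vanishes. Since $S\ge\ep_0I$, we have $\Theta\ge m(m-1)\ep_0^2$, while $(S'+HS)^\circ=-m(e^{mL}-1)^{-1}Z$. So the metric is Schouten negative for a large $L$ which does not depend on $T$. It ends with $S=I$, and it changes lengths by bounded factors.

Constant factors in the coordinate directions do not affect the curvature. We have therefore shown that, for all $\ell_i>0$,
\[
[\ell_1,\ell_2,\dots,\ell_m]\leadsto[\alpha\ell_1,\beta\ell_2,\dots,\beta\ell_m],\qquad\alpha\le CT^{q-1},\quad\beta\le CT^{p-1}.
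\]
Here $\alpha,\beta$ do not depend on the $\ell_i$, and $C$ does not depend on $T$. Apply this $m$ times, with each coordinate in turn playing the role of $\theta_1$. Every $\ell_i$ is multiplied by
\[
\mu=\alpha\beta^{m-1}\le C^m\,T^{\,q+(m-1)p-m}.
\]
By (\ref{key}), $\mu<1$ for large $T$. The smoothing in Lemma \ref{glue} preserves the diagonal form of the metric. \epf

Now let $(E^{n-2},g_E)$ be a closed connected manifold such that
\begin{equation}\label{E}
Ric_{g_E}=-g_E\quad\text{and}\quad TE\oplus\R\ \text{ is trivial}.
\end{equation}
On $E\times\R/\Z$ put $\gamma_{\Lambda,\ell}=\Lambda^2g_E+\ell^2d\theta^2$. In the next lemma it is essential that $\Lambda_0$ does not depend on $\ell$.

\begin{lemma}\label{shrink}
There is $\Lambda_0>0$ such that $(\gamma_{\Lambda,\ell},I)\leadsto(\mu^2\gamma_{\Lambda,\ell},I)$ for all $\Lambda\ge\Lambda_0$ and all $\ell>0$.
\end{lemma}

\pf{Lemma \ref{shrink}} By (\ref{E}), $(E\times\R,g_E+ds^2)$ has an orthonormal coframe $\vartheta^1,\dots,\vartheta^m$ which is invariant under translations in $s$. Normalize the collar of Lemma \ref{flat} so that its initial datum is exactly $[1,\dots,1]$, and consider
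\[
dr^2+\Lambda^2\sum_i a_i(r)^2(\vartheta^i)^2 .
\]
In this frame $S=\operatorname{diag}(a_i'/a_i)$, as on the torus. The terms of (\ref{B}) which involve derivatives along the slices are $O(\Lambda^{-1})$. The bound is uniform, by translation invariance and the compactness of $E$. So the metric is Schouten negative for all $\Lambda$ greater than or equal to some $\Lambda_0$. For any $\ell>0$ it descends to the quotient by $s\mapsto s+\ell/\Lambda$. \epf

Let $P$ be a surface of constant curvature $-K$. On $P\times E$ the tensor $-Ric$ has eigenvalues $K,K,1,\dots,1$. Therefore
\begin{equation}\label{prod}
P\times E\ \text{ is Schouten negative if }\ \tfrac12<K<\tfrac n2 .
\end{equation}
If $K=1$, the product of $E$ with a closed horocycle of length $\ell_*$ has the datum $(\gamma_{1,\ell_*},S_*)$, for the normal pointing away from the cusp. Here $S_*$ is $1$ on $\partial_\theta$ and $0$ on $TE$.

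\begin{prop}\label{cusp}
Let $(\gamma,S)$ be a datum on $E\times\R/\Z$ with $H\ge0$ and $\Theta>0$, and let $\ell_*>0$. Then $(\gamma,S)\leadsto(\gamma_{1,\ell_*},S_*)$.
\end{prop}

\pf{Proposition \ref{cusp}} Let $\ell>0$ be arbitrary. By Lemma \ref{end}, $(\gamma,S)\leadsto(\mu^{-2i}\gamma_{\Lambda_0,\ell},I)$ for some large integer $i$. Applying Lemma \ref{shrink} $i$ times, we obtain
\[
(\gamma,S)\leadsto(\gamma_{\Lambda_0,\ell},I).
\]
It remains to continue from this datum for one value of $\ell$.

Solve (\ref{sys}) with $\kappa_0=1$ and with $b=\Lambda_0$, $a=\ell$, $x=y=1$ at $r=0$. Since $p<1$,
\[
b''=b(y'+y^2)\le-\frac{1-\delta}{2b}.
\]
As long as $b'\ge0$ we have $\Lambda_0\le b\le\Lambda_0(1+r)$, and the solution persists. Since $\int_0^\infty dr/(1+r)=\infty$, $b'$ has a first zero $r_*$. On $[0,r_*]$ we have $a,a'>0$, so Lemma \ref{ode} gives a collar.

Rescale it so that $b(r_*)=1$. Continue with $b\equiv1$ and $a''=Ka$, so that $x'=K-x^2$. If $x>1$ at the junction, take $K=\frac34$; if $x<1$, take $K=\frac32$. In either case $x$ reaches $1$ in finite time, and the metric is Schouten negative by (\ref{prod}). The final datum is $(\gamma_{1,C\ell},S_*)$. The constant $C>0$ does not depend on $\ell$, because the equations for $a$ are linear. Choose $\ell=\ell_*/C$. \epf

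\section{Corrugations}

In this section $(M,g_0)$ and $k\ge2$ are as in Theorem \ref{T3}. Let $\mathcal S$ be the convex cone of symmetric $n\times n$ matrices with eigenvalues in $\Gamma_k$. On it, $F=\sigma_k^{1/k}$ is smooth, concave and elliptic, and $F$ vanishes on $\partial\mathcal S$ (see \cite{Ga,GV}). Since $k\ge2$,
\begin{equation}\label{pointed}
|\A|<\tr\A\quad\text{for }\A\in\mathcal S .
\end{equation}
We write $\A_g=-g^{-1}A_g$. Let $\T$ be the space of trace-free symmetric matrices which annihilate the last basis vector $e_n$, and let $\Pi=e_n\otimes e_n$.

Fix a finite cover of $M$ by coordinate balls and half balls, and use it to define H\"older and Sobolev norms. If $U$ is one of these charts, $\xi$ denotes its last coordinate; in a boundary chart $U\cap\partial M=\{\xi=0\}$. Given a metric $g$, we identify symmetric tensors on $U$ with matrices by a smooth $g$-orthonormal frame with $e_n=\nabla\xi/|\nabla\xi|$. The variable $\theta$ now lies in $S^1=\R/2\pi\Z$.

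\begin{lemma}\label{corr}
Let $g$ be a smooth metric. Let $Y:U\times S^1\to\T\oplus\R\Pi$ be smooth and compactly supported, with mean zero in $\theta$. For large $\omega$ there are smooth metrics $g_\omega$, equal to $g$ outside $U$, such that $\|g_\omega-g\|_{C^1}=O(\omega^{-1})$, $\|g_\omega\|_{C^2}=O(1)$ and
\begin{equation}\label{exp}
-A_{g_\omega}=-A_g+Y(x,\omega\xi)+\omega^{-1}\mathcal E(x,\omega\xi,\omega^{-1}).
\end{equation}
Here $\mathcal E$ is smooth up to $\omega^{-1}=0$, compactly supported in $x$ and periodic in its second argument. On $\partial M$ the unit normal of $g_\omega$ is $(1+O(\omega^{-1}))\nu$, and $h_{g_\omega}=h_g+O(\omega^{-1})$. Both errors are functions bounded in this way in every $C^l(\partial M)$.
\end{lemma}

\pf{Lemma \ref{corr}} Write $Y=Y_\T+s\Pi$. Let $Q(x,\theta)\in\T$ and $w(x,\theta)\in\R$ be the periodic solutions with mean zero of
\[
|d\xi|_g^2\,Q_{\theta\theta}=(n-2)Y_\T,\qquad|d\xi|_g^2\,w_{\theta\theta}=s,
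\]
and put $g_\omega=g+2\omega^{-2}(Q+wg)(x,\omega\xi(x))$. The only terms of order one in the change of the curvature are those in which two derivatives fall on the phase. Since $Q$ is trace free and annihilates $\nabla\xi$, it contributes $-|d\xi|^2Q_{\theta\theta}$ to $Ric$ and nothing to $R$. By (\ref{conf}), $w$ contributes $w_{\theta\theta}\,d\xi\otimes d\xi$ to $-A$. This gives (\ref{exp}). On $\partial M$ the phase is zero, so the $1$-jet of $g_\omega-g$ does not oscillate along $\partial M$. The normal direction is unchanged, because $Qe_n=0$. \epf

Fix a compact set $\mathcal K\subset\mathcal S$ which is invariant under orthogonal conjugation. We first find small loops with a given mean on the level sets of $F$.

\begin{lemma}\label{loop}
There is a smooth map $Y(\A,b,\theta)\in\T\oplus\R\Pi$, defined for $\A$ near $\mathcal K$ and $|b|$ small, which has mean zero in $\theta$ and satisfies
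\[
Y(\A,0,\theta)=0,\qquad F\big(\A+Y(\A,b,\theta)\big)=F(\A)-b^2 .
\]
\end{lemma}

\pf{Lemma \ref{loop}} We first show that $D^2F(\A)[V,V]<0$ whenever $V\ne0$ and $DF(\A)[V]=0$. By hyperbolicity \cite{Ga},
\[
\sigma_k(\A+\tau V)=\sigma_k(\A)\prod_{i=1}^k(1+\tau\mu_i)
\]
with real numbers $\mu_i$. Here $\sum\mu_i=0$, so $D^2F(\A)[V,V]=-\frac1kF(\A)\sum\mu_i^2$. If all $\mu_i$ vanished, the whole line $\A+\R V$ would lie in $\mathcal S$, contrary to (\ref{pointed}).

Fix $0\ne Z\in\T$. Since $DF[\Pi]>0$, the equation $F(\A+\tau Z+s\Pi)=c$ defines a smooth function $s(\A,\tau,c)$ for $(\tau,c)$ near $(0,F(\A))$. At that point $s=0$, $s_c>0$ and
\[
s_{\tau\tau}=-\frac{D^2F(\A)[Z+s_\tau\Pi,Z+s_\tau\Pi]}{DF(\A)[\Pi]}>0 .
\]
The condition $\int_{S^1} s(\A,a\cos\theta,c)\,d\theta=0$ in turn defines a smooth function $c(\A,a)$ for small $|a|$. It is even in $a$, with $c(\A,0)=F(\A)$ and $c_{aa}(\A,0)=-s_{\tau\tau}/(2s_c)<0$. Thus $F(\A)-c(\A,a)=a^2e(\A,a)$, where $e$ is smooth and positive. Solve $b=a\sqrt{e(\A,a)}$ for $a$, and put
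\[
Y=a\cos\theta\,Z+s\big(\A,a\cos\theta,c(\A,a)\big)\Pi .
\]
This map has the required properties. \epf

\begin{lemma}\label{exact}
There are $\delta_0,C_0>0$, depending only on $\mathcal K$, $k$, $g_0$ and the charts, with the following property. Let $g$ be a smooth metric with $\frac12g_0\le g\le2g_0$, $\A_g\in\mathcal K$ and $h_g=\psi\le0$. Let $b$ be a smooth function with compact support in a chart $U$ and $|b|\le\delta_0$. Then there are smooth metrics $\tilde g$, arbitrarily $C^1$-close to $g$, with $\A_{\tilde g}\in\mathcal S$ and
\[
F(\A_{\tilde g})=F(\A_g)-b^2,\qquad h_{\tilde g}=\psi,\qquad\tr\A_{\tilde g}\le\tr\A_g+C_0\max|b| .
\]
\end{lemma}

\pf{Lemma \ref{exact}} We may assume $b\not\equiv0$. Constants $C_0,C_1$ depend only on the data listed in the statement. Constants $C$ may also depend on $g$ and $b$, but not on $\omega$. Put $\alpha=\frac18$, $p=8n$ and $\phi_1=F(\A_g)-b^2>0$.

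Let $g_\omega$ be given by Lemma \ref{corr} for the loops $Y(\A_g(x),b(x),\theta)$ of Lemma \ref{loop}. These loops satisfy $|Y|\le C_1|b|$. We look for $\tilde g=e^{2u}g_\omega$. By (\ref{conf}), we need a zero of the map
\[
\mathcal N(u)=\Big(F\big(g_\omega^{-1}(W^u_{g_\omega}-A_{g_\omega})\big)-\phi_1e^{2u},\ \ u_{\nu_\omega}+h_{g_\omega}-\psi e^u\Big),
\]
which sends a neighborhood of $0$ in $C^{2,\alpha}(M)$ to $C^\alpha(M)\times C^{1,\alpha}(\partial M)$. By (\ref{exp}), $\A_{g_\omega}$ stays in a compact subset of $\mathcal S$ and $\|\A_{g_\omega}\|_{C^\alpha}\le C\omega^\alpha$. By Lemma \ref{loop}, $F(\A_{g_\omega})-\phi_1$ is $O(\omega^{-1})$ in $C^0$ and $O(1)$ in $C^1$. Hence, for $\|u\|_{C^{2,\alpha}}\le\omega^{-1/2}$,
\begin{equation}\label{N}
\|\mathcal N(0)\|\le C\omega^{\alpha-1},\qquad\|D\mathcal N(u)-D\mathcal N(0)\|\le C\omega^\alpha\|u\|_{C^{2,\alpha}}.
\end{equation}

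The linearization is
\[
D\mathcal N(0)u=\big(a_\omega^{ij}(\nabla^2_{g_\omega}u)_{ij}-2\phi_1u,\ \ u_{\nu_\omega}-\psi u\big),\qquad a_\omega=DF(\A_{g_\omega}).
\]
It is invertible, since $\phi_1>0$ and $\psi\le0$ (see \cite[\S6.7]{GT}). We claim that if $\delta_0$ is small, then
\begin{equation}\label{inv}
\|u\|_{C^{2,\alpha}}\le C\omega^{1/4}d,\qquad d:=\|D\mathcal N(0)u\| .
\end{equation}

Fix a smooth $v\ge0$ with $v_\nu=2$ on $\partial M$. The maximum principle, with barriers $\pm d(v+C)$, gives $\|u\|_{C^0}\le Cd$. Next let $a=DF(\A_g)$ and $L_0u=a^{ij}(\nabla_g^2u)_{ij}$. The $L^p$ and Schauder estimates \cite{ADN} give
\begin{align*}
\|\nabla^2u\|_{L^p}&\le C_1\|L_0u\|_{L^p}+C\big(\|u\|_{C^1}+\|u_\nu\|_{C^{1,\alpha}(\partial M)}\big),\\
[\nabla^2u]_\alpha&\le C_1[L_0u]_\alpha+C\big(\|u\|_{C^2}+\|u_\nu\|_{C^{1,\alpha}(\partial M)}\big).
\end{align*}
These are proved by freezing the coefficients on small balls. So the leading constant $C_1$ comes from problems with constant coefficients, and depends only on the bounds for ellipticity and obliqueness. The derivatives of $g$ affect only the radius of the balls, and hence only $C$.

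For large $\omega$ we have $\|a_\omega-a\|_{C^0}\le C_1\delta_0$ and $[a_\omega-a]_\alpha\le C\omega^\alpha$. By Lemma \ref{corr} we also have $\|u_\nu\|_{C^{1,\alpha}(\partial M)}\le C(d+\|u\|_{C^{1,\alpha}})$. Fix $\delta_0$ so small that the terms containing $\|a_\omega-a\|_{C^0}$ can be absorbed into the left sides of both estimates. Since $W^{2,p}$ embeds compactly in $C^{1,\alpha}$, we obtain
\[
\|u\|_{W^{2,p}}\le Cd,\qquad[\nabla^2u]_\alpha\le Cd+C\omega^\alpha\|\nabla^2u\|_{C^0}.
\]
Averaging over balls of small radius $\varrho$ gives
\[
\|\nabla^2u\|_{C^0}\le C\varrho^\alpha[\nabla^2u]_\alpha+C\varrho^{-n/p}\|\nabla^2u\|_{L^p}.
\]
Take $\varrho$ to be a small multiple of $\omega^{-1}$. Since $\alpha+n/p=\frac14$, this proves (\ref{inv}).

By (\ref{N}) and (\ref{inv}), the map $u\mapsto u-D\mathcal N(0)^{-1}\mathcal N(u)$ moves $0$ by at most $C\omega^{-5/8}$. On the ball of radius $\omega^{-1/2}$ in $C^{2,\alpha}$, its Lipschitz constant is at most $C\omega^{-1/8}$. For large $\omega$ it therefore has a fixed point $u$ in this ball, and $u$ is smooth by elliptic regularity. As $\omega\to\infty$ we have $\tilde g\to g$ in $C^1$ and $\A_{\tilde g}=\A_g+Y+o(1)$. This gives the bound on the trace. \epf

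To lower $F$ by an amount which is not small, we need the basic lemma of convex integration, due to Gromov \cite{Gr}. We recall its proof in the form we use.

\begin{lemma}\label{gromov}
Let $\Omega\subset U\times\T$ be open. Suppose that each fiber $\Omega_x$ is connected and contains $0$ in its convex hull. Suppose also that there is a smooth compactly supported $\beta:U\to\T$ with $\beta(x)\in\Omega_x$ for all $x$. Then there is a smooth compactly supported $Y:U\times S^1\to\T$, with mean zero in $\theta$, such that $Y(x,\theta)\in\Omega_x$.
\end{lemma}

\pf{Lemma \ref{gromov}} Choose open sets with $\operatorname{supp}\beta\subset U_1\Subset U_2\Subset U$, and a ball $\mathcal B$ about $0$ which lies in $\Omega_x$ for all $x\in\overline{U_2}\setminus U_1$. For each $x_0\in\overline{U_2}$ there is a smooth path $c:[0,1]\to\T$, with $c(0)=0$, such that $\beta(x_0)+c$ lies in $\Omega_{x_0}$ and has $0$ in the interior of its convex hull. The same then holds for $x$ in a neighborhood of $x_0$. If $x_0\in\operatorname{supp}\beta$, take this neighborhood inside $U_1$. Otherwise take $c$ inside $\mathcal B$.

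Select finitely many such paths $c_i$, with cut-off functions $\zeta_i$ supported in their neighborhoods, so that the sets $\{\zeta_i=1\}$ cover $\overline{U_2}$. Let $\tau_i:S^1\to[0,1]$ be smooth surjections with disjoint supports, and put
\[
Y_0(x,\theta)=\beta(x)+\sum_ic_i\big(\zeta_i(x)\tau_i(\theta)\big).
\]
For $x\in U_2$ this loop lies in $\Omega_x$ and has $0$ in the interior of its convex hull. So there is a smooth positive probability density on $S^1$ for which $Y_0(x,\cdot)$ has mean zero. Locally it can be chosen to depend smoothly on $x$, and then globally by a partition of unity. Reparametrize the loops by these densities. Finally multiply by a cut-off function which is $1$ on $U_1$ and is supported in $U_2$. The loops remain in $\Omega$, because they lie in $\mathcal B$ outside $U_1$. \epf

\section{Proof of Theorem \ref{T1}}

Let $M$ be compact and $n\ge5$. Let $\Sigma$ be a closed orientable hyperbolic surface and $\Sigma'$ a closed orientable hyperbolic $3$-manifold, each scaled so that $Ric=-g$. Put
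\[
E=\Sigma^{(n-2)/2}\quad(n\text{ even}),\qquad E=\Sigma'\times\Sigma^{(n-5)/2}\quad(n\text{ odd}).
\]
Since $T\Sigma\oplus\R$ and $T\Sigma'$ are trivial, $E$ satisfies (\ref{E}).

The product $\Sigma\times\R$ embeds in $\R^3$. By Hirsch \cite{H}, every closed orientable $3$-manifold embeds in $\R^5$. Its normal bundle is an oriented plane bundle with zero Euler class, so $\Sigma'\times\R^2$ embeds in $\R^5$. By induction on the number of factors, $E\times\R^2$ embeds in $\R^n$, and hence in the interior of $M$.

Let $P$ be the complete hyperbolic thrice-punctured sphere, with its cusps cut off along horocycles of a small length $\ell_*$. Embed $P$ in $\R^2$ as a disc with two holes, so that $E\times P\subset M$. By (\ref{prod}), the product metric on $E\times P$ is Schouten negative.

The closure of $M\setminus(E\times P)$ has three components $X_1,X_2,X_3$. Two are copies of $E\times D^2$. The third is the complement of a tubular neighborhood of $E$, which is connected because $E$ has codimension two. Each $X_i$ meets $E\times P$ in a single boundary component $N_i=E\times S^1$.

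By Proposition \ref{convex}, $X_i$ has a Schouten negative metric for which $X_i\cap\partial M$ is totally geodesic and $N_i$ is mean convex. On $N_i$ we have $\Theta>0$ by (\ref{B}). By Proposition \ref{cusp} we can attach a collar to $N_i$, and multiply the metric of $X_i$ by a constant, so that the boundary datum becomes exactly $(\gamma_{1,\ell_*},S_*)$. The three constants can be chosen independently, and the collars do not change the gluing maps. This datum is the one which $E\times P$ induces on $N_i$, for the normal pointing into $E\times P$. Lemma \ref{glue} now gives the required metric on $M$.

Next let $M$ be noncompact, without boundary, and $n\ge4$. Then $M$ has a proper Morse function which is bounded below and has no local maximum. So $M$ is built by attaching a sequence of handles of index at most $n-1$. We attach them one at a time, as in Proposition \ref{convex}. Before each attachment we use Lemma \ref{end} to add a collar of width at least $1$ that ends with a mean convex slice. If there are only finitely many handles, we finish with the whole end of Lemma \ref{end}. Each step changes the previous metric only in an arbitrarily thin neighborhood of its boundary. So the metrics stabilize on compact sets, and the limit is complete and Schouten negative. \epf

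\section{Proof of Theorems \ref{T2} and \ref{T3}}

\pf{Theorem \ref{T3}} Let $U_1,\dots,U_J$ be the charts of Section 5. Choose smooth functions $\chi_i$, compactly supported in $U_i$, with $\sum\chi_i^2=1$. Put $T=\max\tr\A_{g_0}$ and
\[
\mathcal K=\{\A\in\mathcal S:\ F(\A)\ge\min\phi,\ \ \tr\A\le T+2\}.
\]
This set is compact by (\ref{pointed}). Let $\delta_0,C_0$ be given by Lemma \ref{exact}, and let $\phi_0=F(\A_{g_0})$. Fix $\eta>0$ so small that
\[
\phi+2\eta<\phi_0,\qquad\sqrt{3\eta}\le\delta_0,\qquad JC_0\sqrt{3\eta}\le1 .
\]
We change the metric $2J$ times, each time by an arbitrarily small amount in $C^1$.

{\bf Step 1.} {\it An approximate solution.} Let
\[
\phi_i=\phi_0-(\chi_1^2+\dots+\chi_i^2)(\phi_0-\phi-2\eta),
\]
so that $\phi_0\ge\phi_1\ge\dots\ge\phi_J=\phi+2\eta$. We construct metrics $g_i$ with $\A_{g_i}\in\mathcal S$ and
\begin{equation}\label{induc}
|F(\A_{g_i})-\phi_i|<\eta,\qquad\tr\A_{g_i}<T+1,\qquad h_{g_i}=\psi .
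\end{equation}
This holds for $i=0$. Given $g_{i-1}$, write $\A=\A_{g_{i-1}}$, and for $x\in U_i$ let
\[
\Omega_x=\{Z\in\T:\ \A(x)+Z\in\mathcal S,\ \ |F(\A(x)+Z)-\phi_i(x)|<\eta\}.
\]
The subset of $\T$ where $F(\A(x)+Z)>\phi_i(x)-\eta$ is open, convex and bounded, and it contains $0$. The set $\Omega_x$ is obtained from it by removing a compact convex subset, possibly empty. Hence $\Omega_x$ is connected and has $0$ in its convex hull.

To apply Lemma \ref{gromov} we need the section $\beta$. Let $G(x)\in\T$ be the orthogonal projection to $\T$ of the gradient of $F$ at $\A(x)$. Since $n\ge4$, we have $\dim\T=\frac12n(n-1)-1>n$. So for any $\ep>0$ there is $G_0\in\T$ with $|G_0|<\ep$ which is not a value of $G$. The unit field $V=(G_0-G)/|G_0-G|$ satisfies $DF(\A)[V]<\ep$.

By concavity, $s\mapsto F(\A+sV)-\ep s$ has negative derivative for $s\ge0$, as long as $\A+sV\in\mathcal S$. By (\ref{pointed}), this ray reaches $\partial\mathcal S$, where $F=0$, at some $s\le2(T+1)$. Hence there is a unique $s(x)\ge0$ with
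\[
F(\A+sV)-\ep s=F(\A)-(\phi_{i-1}-\phi_i),
\]
because the right side is positive and at most $F(\A)$. The function $s$ is smooth, and it vanishes where $\chi_i=0$. For small $\ep$,
\[
|F(\A+sV)-\phi_i|\le\max_M|F(\A)-\phi_{i-1}|+2\ep(T+1)<\eta .
\]
So $\beta=sV$ is the required section.

Let $Y$ be given by Lemma \ref{gromov}, and apply Lemma \ref{corr} to $g_{i-1}$ and $Y$. Since $Y$ is trace free, $g_\omega$ satisfies the first two conditions of (\ref{induc}) for large $\omega$, with a margin independent of $\omega$. Choose $u$ with $u=0$ and $u_{\nu_\omega}=\psi-h_{g_\omega}$ on $\partial M$, and with $\|u\|_{C^2}=O(\omega^{-1})$. For large $\omega$, the metric $g_i=e^{2u}g_\omega$ satisfies (\ref{induc}).

{\bf Step 2.} {\it The exact solution.} By (\ref{induc}), $\eta<F(\A_{g_J})-\phi<3\eta$. So the functions
\[
b_i=\chi_i\sqrt{F(\A_{g_J})-\phi}
\]
are smooth, and $|b_i|\le\sqrt{3\eta}\le\delta_0$. Starting from $g_J$, apply Lemma \ref{exact} successively with $b_1,\dots,b_J$. At every stage $F\ge\phi$ and the trace is at most $T+1+JC_0\sqrt{3\eta}\le T+2$. Thus the curvature stays in $\mathcal K$, and the lemma remains applicable. The last metric $g$ satisfies
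\[
F(\A_g)=F(\A_{g_J})-\sum_ib_i^2=\phi\quad\text{on }M,\qquad h_g=\psi\quad\text{on }\partial M .
\]
This proves the theorem. \epf

\pf{Theorem \ref{T2}} Let $g_*$ be the metric given by Theorem \ref{T1}. Choose a smooth function $v$ with $v=0$ and $v_\nu=\psi$ on $\partial M$, and put $g_0=\ep^2e^{2\ep v}g_*$. Since $h_{g_*}=0$, (\ref{conf}) gives $h_{g_0}=\psi$. For small $\ep$ the metric $g_0$ is Schouten negative, and $F(\A_{g_0})=\ep^{-2}(F(\A_{g_*})+O(\ep))>\phi$. Theorem \ref{T3} gives a smooth solution of (\ref{main}) with $t=1$. The last assertion is the case $k=n$, $\phi\equiv1$. \epf

\begin{thebibliography}{99}
\bibitem{ADN} S. Agmon, A. Douglis and L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions I, Comm. Pure Appl. Math. 12 (1959), 623--727.
\bibitem{ART} F. Aliouane, L. Rifford and M. Theilli\`ere, Almost prescribing scalar curvature by mixed convex integration, arXiv:2505.08384.
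\bibitem{Au} T. Aubin, M\'etriques riemanniennes et courbure, J. Differential Geom. 4 (1970), 383--424.
\bibitem{Br} R. Brooks, A construction of metrics of negative Ricci curvature, J. Differential Geom. 29 (1989), 85--94.
\bibitem{DN1} J.A.J. Duncan and L. Nguyen, The $\sigma_k$-Loewner--Nirenberg problem on Riemannian manifolds for $k<n/2$, arXiv:2310.01346.
\bibitem{DN2} J.A.J. Duncan and L. Nguyen, The $\sigma_k$-Loewner--Nirenberg problem on Riemannian manifolds for $k=n/2$ and beyond, arXiv:2507.16394.
\bibitem{FG} H. Fang and M.J. Gursky, Admissibility, topology, and the $\sigma_k$-Loewner--Nirenberg problem, arXiv:2606.16033.
\bibitem{GY} L.Z. Gao and S.T. Yau, The existence of negatively Ricci curved metrics on three manifolds, Invent. Math. 85 (1986), 637--652.
\bibitem{Ga} L. G{\aa}rding, An inequality for hyperbolic polynomials, J. Math. Mech. 8 (1959), 957--965.
\bibitem{GT} D. Gilbarg and N.S. Trudinger, Elliptic Partial Differential Equations of Second Order, Springer, 2001.
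\bibitem{Gr} M. Gromov, Partial Differential Relations, Springer, 1986.
\bibitem{GV} M.J. Gursky and J.A. Viaclovsky, Fully nonlinear equations on Riemannian manifolds with negative curvature, Indiana Univ. Math. J. 52 (2003), 399--420.
\bibitem{H} M.W. Hirsch, The imbedding of bounding manifolds in euclidean space, Ann. of Math. 74 (1961), 494--497.
\bibitem{LM} H.B. Lawson and M.-L. Michelsohn, Embedding and surrounding with positive mean curvature, Invent. Math. 77 (1984), 399--419.
\bibitem{LZ} A. Li and H. Zhu, Some fully nonlinear problems on manifolds with boundary of negative admissible curvature, arXiv:1102.3308.
\bibitem{LN} Y.Y. Li and L. Nguyen, Solutions to the $\sigma_k$-Loewner--Nirenberg problem on annuli are locally Lipschitz and not differentiable, J. Math. Study 54 (2021), 123--141.
\bibitem{LNX} Y.Y. Li, L. Nguyen and J. Xiong, Regularity of viscosity solutions of the $\sigma_k$-Loewner--Nirenberg problem, arXiv:2203.05254.
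\bibitem{L1} J. Lohkamp, Negatively Ricci curved manifolds, Bull. Amer. Math. Soc. 27 (1992), 288--291.
\bibitem{L2} J. Lohkamp, Metrics of negative Ricci curvature, Ann. of Math. 140 (1994), 655--683.
\bibitem{L3} J. Lohkamp, Scalar curvature and hammocks, Math. Ann. 313 (1999), 385--407.
\bibitem{Mia} P. Miao, Positive mass theorem on manifolds admitting corners along a hypersurface, Adv. Theor. Math. Phys. 6 (2002), 1163--1182.
\bibitem{Mil} J. Milnor, Lectures on the $h$-Cobordism Theorem, Princeton University Press, 1965.
\bibitem{V} J.A. Viaclovsky, Conformal geometry, contact geometry, and the calculus of variations, Duke Math. J. 101 (2000), 283--316.
\bibitem{Y} R. Yuan, Notes on conformal metrics of negative curvature on manifolds with boundary, arXiv:2308.05979.
\end{thebibliography}
\end{document}
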